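\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}

\title[A selection principle for mean curvature flow]{A selection principle for mean curvature flow at non-generic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which continuation of a mean curvature flow is seen in the limit of vanishing noise. Suppose the flow of a smooth closed surface in $\R^3$ has exactly one non-generic singular point at the first time such a point occurs. If white noise of size $\eps$ is added to the normal velocity, then, as $\eps\to0$, the perturbed flows converge almost surely, past the singular time, to the outer flow or to the inner flow. Each occurs with probability $\frac12$. The same holds for hypersurfaces of dimension at most six whose first singularity is a single conical point. In particular, among all self-expanders asymptotic to the cone of such a point, only the outermost ones are selected.
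\end{abstract}

\maketitle

\section{Introduction}
A family $\{M_t\}$ of hypersurfaces in $\R^{n+1}$, $n\ge2$, with unit normal $\nu$ is a \emph{mean curvature flow} if its normal velocity is
$$
V=-H,\qquad H=\operatorname{div}_{M_t}\nu .
$$
A hypersurface $\Sigma$ is a \emph{self-expander} if $\{\sqrt t\,\Sigma\}_{t>0}$ is such a flow. Every self-expander asymptotic to a cone gives a way of flowing out of that cone, and there may be many of them \cite{AIC}. Bernstein and Wang \cite{BW} used an integer degree to find an open set of cones in $\R^3$ that have strictly unstable self-expanders as well as stable ones. Hoffman, Mart\'in and White \cite{HMW} found cones of self-shrinkers that have self-expanders of arbitrarily large genus.

This ambiguity affects closed surfaces. Ilmanen and White \cite{IW} constructed smooth closed surfaces in $\R^3$ whose flow ceases to be unique at a single singular point. Chen \cite{Chen} constructed closed flows that leave a conical point along a prescribed self-expander. One would therefore like to know which continuation is the right one.

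A natural proposal is to consider
\begin{equation}\label{NoiseEqn}
V=-H+\eps\,\dot B(t),
\end{equation}
where $B$ is a Brownian motion, and to let $\eps\to0$. Dirr, Luckhaus and Novaga \cite{DLN} and Souganidis and Yip \cite{SY} studied this limit for particular configurations of touching curves in the plane, and found that the two extreme evolutions are selected. To our knowledge, the limit has not been identified in any case where the mean curvature flow of a smooth closed hypersurface loses uniqueness. We identify it here.

Let $K_0$ be a compact domain with smooth boundary $M_0$. Let $u_0$ be the signed distance to $M_0$, positive in $K_0$ and truncated at $\pm1$. A \emph{perturbation} is a pair of smooth functions $g(x)$ and $f(x,t)$, both independent of $x$ for large $|x|$. It determines the viscosity solution $u^\eps$ of
\begin{equation}\label{LevelEqn}
u_t=\Delta u-\frac{D^2u(Du,Du)}{|Du|^2}+\eps f|Du|,\qquad u(\cdot,0)=u_0+\eps g .
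\end{equation}
The zero set of $u^\eps$ moves with outward velocity $-H+\eps f$. For a smooth path $\omega\colon[0,\infty)\to\R$, write $u^{\eps\omega}$ for the solution with $g=\omega(0)$ and $f=\omega'$. This extends by continuity to all continuous $\omega$ (see Lemma \ref{PathLem}), and $u^{\eps B}$ is the solution of \eqref{NoiseEqn} in the sense of Lions and Souganidis \cite{LS}.

Let $u$ be the unperturbed solution and set
$$
\cK^\pm=\{\pm u\ge0\}\subset\R^{n+1}\times[0,\infty),\qquad \cM^\pm=\partial\cK^\pm .
$$
Then $\cM^+$ is the \emph{outer flow} and $\cM^-$ is the \emph{inner flow} \cite{HW}. Every weak flow of $M_0$ lies between them. We say that $u^\eps$ \emph{selects $\cM^\pm$ on $[0,b)$} if, on each compact subset of $\operatorname{int}\cK^\pm\cap\{t<b\}$, one has $\pm u^\eps>0$ for all small $\eps>0$. Since $u^\eps\to u$, the opposite inequality always holds on compact sets disjoint from $\cK^\pm$. So in this case the perturbed flows converge to $\cM^\pm$.

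For $n=2$, a singular point is \emph{generic} if its tangent flows are round spheres or cylinders. For $n\ge3$ it is convenient to call no singular point generic. A singular point is \emph{conical} if it has a tangent flow given by a smooth asymptotically conical self-shrinker of multiplicity one. Let $T$ be the first time at which $\cM^+$ has a non-generic singular point. The flow is unique up to time $T$ \cite{HW,CHH}. Throughout the paper we assume that
\begin{equation}\label{HypEqn}
T<\infty\mbox{ and, if $n\ge3$, the singular points at time $T$ are conical.}
\end{equation}
For surfaces this places no restriction on the tangent flows at time $T$, and it allows generic singularities before and at that time. There are finitely many non-generic points $p_1,\dots,p_k$ at time $T$. Let $T^\pm\in[T,\infty]$ be the infimum of the later times at which $\cM^\pm$ has a non-generic singular point. One has $T^\pm>T$ for $n=2$ by \cite{BK}, and for $3\le n\le6$ by \cite{CS,CDHS}.

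\begin{thm}\label{MainThm}
Suppose that $2\le n\le6$, that \eqref{HypEqn} holds and that $k=1$. There is a probability measure $\mu\ne\delta_0$ on $[0,T]$ such that, for every continuous path $\omega$,
$$
\pm\int\omega\,d\mu>0\quad\Longrightarrow\quad u^{\eps\omega}\mbox{ selects $\cM^\pm$ on $[0,T^\pm)$.}
$$
In particular, $\int B\,d\mu$ is almost surely nonzero and has each sign with probability $\frac12$. According to this sign, the solutions of \eqref{NoiseEqn} select the outer flow or the inner flow.
\end{thm}

The theorem applies to the examples of \cite{IW}. It has the following consequence for self-expanders.

\begin{cor}\label{ExpanderCor}
Suppose $2\le n\le6$ and the only singular point at the first singular time $T$ is a conical point $p$, with cone $\mathcal C$. Almost surely, the flow $M_t$ selected by \eqref{NoiseEqn} is smooth for a short time after $T$, and $(t-T)^{-1/2}(M_t-p)$ converges, as $t\searrow T$, to an outermost self-expander of $\mathcal C$. This self-expander is stable.
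\end{cor}

Thus unstable self-expanders are never selected, and neither are stable ones that lie strictly between the outermost two. We deduce Theorem \ref{MainThm} from a deterministic criterion, valid in every dimension.

\begin{thm}\label{CriterionThm}
Suppose \eqref{HypEqn} holds. There are linear functionals $\ell_1,\dots,\ell_k$ on the space of perturbations, with $\ell_i(1,0)=1$ and $\ell_i(0,1)>0$, that have the following property. If $\pm\ell_i(g,f)>0$ for all $i$, then, for some $\delta>0$, the solutions of \eqref{LevelEqn} select $\cM^\pm$ on $[0,\max\{T+\delta,T^\pm\})$.
\end{thm}

When $k=1$, every perturbation outside one hyperplane therefore selects the outer or the inner flow.

The proof has three parts. We first show that the flow is differentiable in $\eps$ through its generic singularities. The derivative $J$ solves the Jacobi equation on the regular set. We then prove a Harnack inequality at $(p_i,T)$. It shows that the ratio of $J$ to a fixed positive Jacobi field has a limit there, and this limit is $\ell_i$. Finally, we construct barriers that carry the sign of $J$ through the singularity.

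Several of the ideas have precedents. The growth of positive Jacobi fields at conical singularities is central to the work of Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS} and of Sun and Xue \cite{SX} on perturbing such singularities away. Hershkovits and White \cite{HW} combine the arrival time near mean convex singularities with the distance function elsewhere, and our barriers develop that idea. The passage from a Harnack inequality to a ratio limit is classical in potential theory.

\begin{rem}
By \cite[Theorem 1.9]{BK}, when $n=2$ the number of non-generic singular points of $\cM^\pm$ is at most the genus of $M_0$. So for a torus with $T<\infty$ one has $k=1$ and $T^\pm=\infty$, and Theorem \ref{MainThm} describes the limit for all time.
\end{rem}

\begin{rem}
For $k>1$ the proof gives measures $\mu_1,\dots,\mu_k$, and the implication in Theorem \ref{MainThm} holds whenever the numbers $\int\omega\,d\mu_i$ have a common sign. If the symmetries of $M_0$ permute the $p_i$ transitively, then these measures coincide and the whole theorem holds. We do not identify the limit when the signs differ, or after the time $T^\pm$.
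\end{rem}

\section{Notation and background}
\subsection{Basic notions}
Points of spacetime are written $X=(x,t)$, and all rescalings are parabolic. We write $\cK$ for either of $\cK^\pm$ and $\cM$ for its boundary, with time slices $K_t$ and $M_t$. The normal $\nu$ points out of $K_t$, and $A$ is the second fundamental form. The ambient spatial derivative is $D$ and the intrinsic one is $\nabla$. Near a regular point, $d$ denotes the signed distance to $M_t$, positive outside $K_t$. On $\cM$ one has $(Dd,d_t)=(\nu,H)$.

On the regular set, let $\partial_t$ be the normal time derivative and put
$$
L=\partial_t-\Delta_{M_t}-|A|^2 .
$$
Solutions of $LP=0$ are \emph{Jacobi fields}, and $H$ is one of them. The normal graph of $\eps\phi$ has
\begin{equation}\label{GraphEqn}
V+H=\eps L\phi+O(\eps^2).
\end{equation}
An ambient function $\psi$ satisfies $(\partial_t-\Delta_{M_t})\psi=\psi_t-\operatorname{tr}_{TM_t}D^2\psi$. Differential inequalities for semicontinuous functions are meant in the viscosity sense \cite{CIL}. As usual for parabolic equations, they may also be tested at maxima over backward neighborhoods.

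\subsection{Subsolutions}
A smooth function $\theta$ \emph{supports} a closed set $\cA$ at $X\in\cA$ if $\theta(X)=0$ and $\theta\ge0$ on $\cA$ near $X$. Let $\Delta'\theta$ be the trace of $D^2\theta$ on $(D\theta)^\perp$. We call $\cA$ a \emph{subsolution with forcing $f$} if every supporting function satisfies, at $X$,
$$
\theta_t\le\Delta'\theta+f|D\theta|\ \mbox{ if }D\theta\ne0,\qquad \theta_t\le0\ \mbox{ if }D\theta=0\mbox{ and }D^2\theta=0 .
$$
This is equivalent to the indicator of $\cA$ being a viscosity subsolution. It implies $\theta_t\le n|D^2\theta|+f|D\theta|$ in all cases.

We use the following standard facts \cite{BSS,Giga}. The set $\{\pm u^\eps\ge0\}$ is a subsolution with forcing $\pm\eps f$. If $\cA$ is a subsolution on $[a,b]$ with forcing at most $\pm\eps f$, and $\pm u^\eps>0$ on $\cA\cap\{t=a\}$, then $\pm u^\eps>0$ on $\cA$. Unbounded sets cause no difficulty, because on bounded time intervals $u^\eps$ is constant outside a compact set.

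\subsection{Continuous paths}
The following observation, in the spirit of \cite{LS,SY}, reduces \eqref{NoiseEqn} to smooth perturbations.

\begin{lem}\label{PathLem}
If $\omega\le\tilde\omega$ are smooth on $[0,b]$, then $u^\omega\le u^{\tilde\omega}$ for $t\le b$. Consequently $\omega\mapsto u^\omega$ is $1$-Lipschitz in the supremum norms, and it extends to an order preserving map on continuous paths.
\end{lem}

\begin{proof}
For constants $s$ one has $u^{\omega+s}=u^\omega+s$. So the second claim follows from the first, and we may assume $h=\tilde\omega-\omega>0$. Let
$$
U(x,t)=\max_{|y-x|\le h(t)}u^\omega(y,t).
$$
Suppose $\phi$ touches $U$ from above at $(x,t)$, and the maximum is attained at $y=x+h(t)\xi$. Then $\phi(y'-h(t')\xi,t')$ touches $u^\omega$ from above at $(y,t)$. The restriction of $\phi(\cdot,t)$ to $\bar B_{h(t)}(y)$ has a local minimum at $x$, so $\xi\cdot D\phi=|D\phi|$. Hence $U$ is a subsolution of the equation with forcing $\omega'+h'=\tilde\omega'$. As $u_0$ is $1$-Lipschitz, $U\le u^{\tilde\omega}$ at $t=0$. By comparison, $u^\omega\le U\le u^{\tilde\omega}$.
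\end{proof}

\subsection{The outer and inner flows}\label{FactsSec}
We rely on the following results.
\begin{enumerate}
\item The set $\cM$ is the support of a unit-regular, cyclic, integral Brakke flow, which is a limit of flows of level sets of $u$ lying outside $\cK$. See \cite[Appendix B]{HW} and \cite[Section 2]{CDHS}. Its singular set is closed. Near a regular point $\cK$ is the closed region on one side of $\cM$, since level sets approaching from both sides would give multiplicity at least two.
\item For $t<T$ one has $\cM^+=\cM^-=\{u=0\}$ \cite{HW,CHH}.
\item Let $n=2$. Then almost every time is regular, and there are finitely many non-generic singular points. Every tangent flow has the form $\sqrt{-t}\,\Sigma$, where $\Sigma$ is a smooth properly embedded self-shrinker of multiplicity one. It has finitely many ends, each asymptotically conical or cylindrical, and their links are disjoint \cite[Theorems 1.1, 1.2, 1.9 and 1.10]{BK}. So away from the spacetime origin the Gaussian density of a tangent flow is at most $\lambda_1$, the entropy of the cylinder.
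\item Let $n\ge3$. The tangent flow at a conical point is unique \cite{CS}. Its density is at most $1$ away from the origin, so the singular points at time $T$ are isolated.
\item An ancient, unit-regular, cyclic, integral Brakke flow in $\R^3$ with entropy at most $\lambda_1$ is a static plane, a shrinking sphere, a shrinking cylinder, a bowl or an ancient oval \cite[Theorem 1.2]{CHH}.
\end{enumerate}
The self-shrinkers above are connected, by the Frankel property.

We call the four non-flat flows in (5) \emph{models}. A model is connected and convex with $H\ne0$. It is smooth until it vanishes, if it does, at a point or a line. If $t_0$ precedes that time, then on $\{t\le t_0\}$ the function $|H|$ is bounded and has infimum zero. Convergence of our flows to a plane or a model is in the local Hausdorff sense, and it is smooth away from the vanishing set \cite{White}.

Let $\cR$ be the set of regular points with $t<T$. Fix a smooth function $q(x)$ that equals $|x-p_i|^2$ near $p_i$ and is positive away from the $p_i$. On $\cR$ put
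$$
\tau=T-t,\qquad \rho=\sqrt{q(x)+\tau},\qquad w=1+\rho|H| .
$$

\begin{lem}\label{LimitLem}
Let $X_j\in\cM$ converge to $X$ and let $s_j\to0$. Suppose that either
\begin{enumerate}
\item[(a)] $X$ is a generic singular point, or
\item[(b)] $X=(p_i,T)$, $t_j<T$ and $s_j/\rho(X_j)\to0$.
\end{enumerate}
Then a subsequence of the rescalings of $\cM$ by $s_j^{-1}$ about $X_j$ converges to a static plane or a model. In case \textup{(a)}, whether $\cK$ lies on the convex side of such a model depends only on $X$.
\end{lem}

\begin{proof}
In case (a), the monotonicity formula bounds the entropy of the limit by the density at $X$, which is at most $\lambda_1$. In case (b), first rescale by $\rho(X_j)^{-1}$ about $X$. The $X_j$ subconverge to a point other than the origin, and the density of a tangent flow at that point bounds the entropy of the limit. This bound is at most $\lambda_1$ if $n=2$ and at most $1$ if $n\ge3$. The first claim follows from (5) and the local regularity theorem.

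Suppose the limit in case (a) is a model. Choose $S_j\ge s_j$ tending to zero so slowly that the rescalings by $S_j^{-1}$ about $X_j$ subconverge to a tangent flow at $X$. By monotonicity, no limit at scales in $[s_j,S_j]$ is a plane. Hence, for large $j$ and every $s\in[s_j,S_j]$, the nonempty set $M_{t_j-s^2}\cap B_{3s}(x_j)$ is regular and $H$ has a strict sign on it. By continuity this sign does not depend on $s$. Applying this to sequences that alternate between two given ones, with slowly varying $S_j$, shows that the sign is that of $H$ on $M_{t-s^2}\cap B_{3s}(x)$ for all small $s$.
\end{proof}

Call a generic singular point \emph{inward} if $\cK$ lies on the convex side, and \emph{outward} otherwise. By the lemma, both kinds form relatively open subsets of the singular set.

Let $r(X)$ be the supremum of the $r\le1$ such that $\cM$ is regular, with $|A|\le1/r$, in $B_r(x)\times(t-r^2,t+r^2)$. Put $r=0$ at singular points. If the $X_j$ in Lemma \ref{LimitLem} are regular and $s_j=r(X_j)$, then the limit is a model that is regular at the origin. So, near any compact set of generic singular points, there is a $\kappa>0$ with
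\begin{equation}\label{HScaleEqn}
|H|\ge\kappa/r
\end{equation}
at regular points. Moreover, $H\to+\infty$ at inward points and $H\to-\infty$ at outward points. In the same way, \eqref{HScaleEqn} holds at all points of $\cR$ where $r/\rho$ is small. Thus $1/r\le Cw/\rho$ on $\cR$, and interior estimates give
\begin{equation}\label{CurvEqn}
|\nabla^lA|\le C_l\,(w/\rho)^{l+1}\quad\mbox{on }\cR .
\end{equation}

\section{Barriers}
A smooth vector field $Z=(Y,\zeta)$ with compact support in $\R^{n+1}\times(0,\infty)$ is \emph{admissible} if $\spt Y$ contains no singular point of $\cM$ and $\spt\zeta$ contains no non-generic one. For small $\eps$ the map $\Phi_\eps=\mathrm{id}+\eps Z$ is a diffeomorphism. It displaces the regular set outward by
\begin{equation}\label{DisplaceEqn}
\eps\,(Y\cdot\nu+\zeta H)+O(\eps^2),
\end{equation}
locally uniformly. We show that a small spatial neighborhood of $\Phi_\eps(\cK)$ is a subsolution. It will be important that the size of this neighborhood does not depend on $Y$.

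\begin{prop}\label{BarrierProp}
Let $Z=(Y,\zeta)$ be admissible. There are $c_0=c_0(\zeta)>0$ and $\Lambda=\Lambda(Z)>0$ with the following property. Given $a>0$ and $F\ge0$, put
$$
c(t)=2c_0-(\Lambda+F)(t-a),\qquad b=a+\frac{c_0}{\Lambda+F}.
$$
For all small $\eps$, the set
$$
\cA_\eps=\{(x,t)\colon a\le t\le b,\ |x-y|\le\eps c(t)\mbox{ for some }(y,t)\in\Phi_\eps(\cK)\}
$$
is a subsolution on $[a,b]$ with forcing $-\eps F$.
\end{prop}

\begin{proof}
Let $\theta$ support $\cA_\eps$ at $(x,t)$, where $a<t<b$, and put $h=\eps c(t)$. Write $x=y+he$, with $|e|\le1$ and $(y,t)=\Phi_\eps(\hat X)$, $\hat X\in\cK$. Then
$$
\tilde\theta(y',t')=\theta(y'+\eps c(t')e,t')\quad\mbox{and}\quad\hat\theta=\tilde\theta\circ\Phi_\eps
$$
support $\Phi_\eps(\cK)$ at $(y,t)$ and $\cK$ at $\hat X$, respectively.

Suppose first that $D\theta=0$, $D^2\theta=0$ and $\theta_t>0$. For any $\gamma>0$ we may then replace $\theta$ by $t'-t+\gamma|x'-x|^2$. This gives $\hat\theta_t=1+O(\eps)$ and $D^2\hat\theta=O(\eps+\gamma)$, which is impossible because $\cK$ is a subsolution.

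So we may assume $|D\theta|=1$. Then $B_h(x)\times\{t\}$ is disjoint from $\Phi_\eps(\cK)$. Since $\theta(\cdot,t)\ge0$ on $\bar B_h(y)$ near $x$, we have $e=-D\theta$ and $\Delta'\theta\ge-n/h$. Put
$$
v=\tilde\theta_t(y,t)=\theta_t+\eps(\Lambda+F).
$$
We must show that
\begin{equation}\label{GoalEqn}
v\le\Delta'\theta+\eps\Lambda .
\end{equation}
This is clear if $v\le-n/h$. It also holds if $\hat X\notin\spt Z$, because then $\tilde\theta$ supports $\cK$. Assume from now on that $v>-n/h$ and $\hat X\in\spt Z$. The spacetime gradient of $\hat\theta$ does not vanish, so $\hat X\in\cM$.

Fix $r_*=r_*(Z)>0$ so small that the points of $\cM\cap\spt Z$ with $r<r_*$ stay a definite distance from $\spt Y$ and, when regular, satisfy \eqref{HScaleEqn} with $\kappa=\kappa(\zeta)$. If $r(\hat X)\ge r_*$, then $\Phi_\eps(\cM)$ is a smooth moving hypersurface near $(y,t)$, with velocity $v$ at that point. Its mean curvature $H'$ satisfies $|v+H'|\le\eps\Lambda$ for some $\Lambda=\Lambda(Z)$, and $\Delta'\theta\ge-H'$. This gives \eqref{GoalEqn}.

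It remains to treat $r(\hat X)<r_*$. In this case $Y=0$ near $\hat X$, and at $\hat X$
\begin{equation}\label{GradEqn}
D\hat\theta=-e+\eps vD\zeta,\qquad\hat\theta_t=v(1+\eps\zeta_t).
\end{equation}
We claim that there is a $C_1=C_1(\zeta)$ such that, if $c_0\ge C_1$ and $\eps$ is small, then
\begin{equation}\label{ScaleEqn}
r(\hat X)\ge h/C_1 .
\end{equation}
Otherwise there is a sequence of such configurations with $c_0\to\infty$, $h\to0$ and $r(\hat X)/h\to0$, along which $\hat X$ converges to a generic singular point.

Suppose this point is inward. Then eventually $\hat X=(\hat x,\hat t)$ is either a regular point with $H>0$ or an inward singular point. In both cases $(\hat x,\hat t-s^2)\in\cK$ for small $s$, so $v\le0$. Hence $\eps|v|\le n/c_0$, and \eqref{GradEqn} gives $|D\hat\theta|\ge\frac12$. At an inward singular point $\cK$ contains $B_s(\hat x)\times\{\hat t-s^2\}$ for small $s$, which forces $D\hat\theta=0$. So $\hat X$ is regular, and
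$$
H(\hat X)=-\hat\theta_t/|D\hat\theta|\le3n/h.
$$
By \eqref{HScaleEqn}, this contradicts $r(\hat X)/h\to0$.

Suppose instead that the point is outward. Rescale by $h^{-1}$ about $\hat X$. Since $r(\hat X)/h\to0$, the limit in Lemma \ref{LimitLem} is a model that vanishes at time $0$, and $\cK$ lies on its concave side. So the rescaled sets $\cK$ eventually contain a spacetime neighborhood of any given point at time $0$ off the vanishing set. Since $c_0\to\infty$, the rescaled maps $\Phi_\eps$, translated to fix the origin, converge to the identity. This contradicts the disjointness of $B_h(x)\times\{t\}$ and $\Phi_\eps(\cK)$, and proves \eqref{ScaleEqn}.

Now write $r=r(\hat X)$ and rescale by $r^{-1}$ about $\hat X$. The flow has bounded derivatives near the origin, and there $\Phi_\eps$ differs from a translation by at most $C(\zeta)\eps/r$ in $C^2$. By \eqref{ScaleEqn}, $\eps/r\le C_1/c_0$, which is small if $c_0$ is large. Thus $\Phi_\eps(\cM)$ is a smooth moving hypersurface near $(y,t)$, and at that point its curvature satisfies
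$$
|v+H'|\le C\eps r^{-2},\qquad C^{-1}r^{-1}\le|A'|\le2r^{-1},
$$
with $C=C(\zeta)$. Let $\kappa_i'$ be its principal curvatures. Because $\theta(\cdot,t)\ge0$ near $x$ on the $h$-neighborhood of this hypersurface, we have $1+h\kappa_i'>0$ and
$$
\Delta'\theta\ge-\sum_i\frac{\kappa_i'}{1+h\kappa_i'}\ge-H'+\frac{h|A'|^2}{1+h|A'|}\ge-H'+\frac{c_0\,\eps r^{-2}}{C^2(1+2C_1)} .
$$
For $c_0=c_0(\zeta)$ large, the right side is at least $v$. This proves \eqref{GoalEqn}.
\end{proof}

As a first application, the flow is stable at a linear rate through generic singularities.

\begin{prop}\label{StableProp}
Let $0<a<b$. Suppose $a$ is a regular time of $\cM=\cM^\pm$ and there is no non-generic singular point in $[a,b]$. Let $\eta=\eta(\eps)\ge\eps$ tend to zero, and suppose
\begin{equation}\label{StartEqn}
\pm u^\eps(\cdot,a)>0\quad\mbox{on }\{x\in K_a\colon\dist(x,M_a)\ge\eta\}.
\end{equation}
There is a $C$ with the following property. If $X_\eps\to X$ along a sequence $\eps\to0$, with $a\le t_\eps\le b$ and $\pm u^\eps(X_\eps)\le0$, then $X\notin\operatorname{int}\cK$. If also $X$ is a regular point of $\cM$, then
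$$
\liminf\eta^{-1}d(X_\eps)\ge-C(1+|H(X)|).
$$
\end{prop}

\begin{proof}
The inward and outward points with $a\le t\le b$ form disjoint compact sets. Choose $\zeta$, with no non-generic point in its support, so that $\zeta H=-|H|$ near these sets. Let $c_0=c_0(\zeta)$. Since $|H|\to\infty$ at the singular points, there is a $Y$ such that $(Y,\zeta)$ is admissible and
$$
-C(1+|H|)\le Y\cdot\nu+\zeta H\le-2c_0-2
$$
at regular points with $a\le t\le b$.

Apply Proposition \ref{BarrierProp} with $\eta$ in place of $\eps$ and with $F=\sup_{t\le b}|f|$. Put $\delta=c_0/(\Lambda+F)$. By \eqref{DisplaceEqn}, the initial slice of $\cA_\eta$ lies in the set in \eqref{StartEqn}. Hence $\pm u^\eps>0$ on $\Phi_\eta(\cK)$ for $a\le t\le\min\{a+\delta,b\}$, and both conclusions follow on this interval. Moreover, \eqref{StartEqn} holds at any regular time $a'\in(a+\delta/2,a+\delta)$ with $a'<b$, after $\eta$ is multiplied by a constant. Such times are dense, and we may use the same $Z$ and $\delta$ again. After finitely many steps we reach $b$.
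\end{proof}

\section{Linearization through generic singularities}
We next show that the generic singular points need no boundary condition for the Jacobi equation.

\begin{prop}\label{MaxProp}
Let $b<T$ and let $v$ be upper semicontinuous on $\cR\cap\{t\le b\}$. Suppose that $Lv\le0$ where $v>0$, that $v\le0$ at $t=0$ and that $v\le C(1+|H|)$. Then $v\le0$.
\end{prop}

\begin{proof}
Replace $v$ by $\max\{v,0\}$ and suppose it is not zero. Let $G=1+H^2$. Since $v/G\to0$ at the singular set, $e^{-jt}v/G$ attains a positive maximum at a regular point $X_j$ with $t_j>0$. At that point $jG+LG\le0$. So, as $j\to\infty$, a subsequence of the $X_j$ converges to a generic singular point.

For $t\le t_j$ we have $v/v(X_j)\le G/G(X_j)$. Rescale by $|H(X_j)|$ about $X_j$. By Lemma \ref{LimitLem} and \eqref{HScaleEqn}, the flows subconverge smoothly on $\{t\le0\}$ to a model, which we orient so that $H>0$. The upper relaxed limit $v_\infty$ of $v/v(X_j)$ satisfies
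$$
Lv_\infty\le0,\qquad0\le v_\infty\le H^2,\qquad v_\infty(0,0)=1 .
$$
Thus $z=v_\infty/H$ satisfies $z\le H$ and
$$
(\partial_t-\Delta_{M_t})z-2\nabla\log H\cdot\nabla z\le0 .
$$
As $H$ is bounded, $S=\sup z$ lies in $[1,\infty)$.

Translate to the origin a sequence of points at which $z\to S$. At these points $H$ is bounded above and below, so a subsequence of the flows converges to another model. On it the upper relaxed limit of $z$ attains its maximum $S$ at the origin, and is still at most $H$. By the strong maximum principle it equals $S$ for all $t<0$. So $H\ge1$ for all $t<0$, which holds on no model.
\end{proof}

Proposition \ref{MaxProp} also applies on an open subset of $\cR$, to a continuous $v$ that is nonpositive on the relative boundary. One extends $\max\{v,0\}$ by zero. We refer to both forms as the maximum principle.

\begin{prop}\label{LinearProp}
For each perturbation there is a unique smooth $J=J[g,f]$ on $\cR$ with
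$$
LJ=f,\qquad J|_{t=0}=g,\qquad\sup_{t\le b}\frac{|J|}{1+|H|}<\infty\ \mbox{ for all }b<T .
$$
Let $a<T$ be a regular time and $\gamma>0$. For small $\eps$, $u^\eps(\cdot,a)$ is positive on and inside the normal graph of $\eps(J-\gamma)$ over $M_a$, and negative on and outside that of $\eps(J+\gamma)$.
\end{prop}

\begin{proof}
We use the orientation of $\cK^+$. Uniqueness follows from Proposition \ref{MaxProp}. For $X\in\cR$ define
$$
\overline J(X)=\limsup_{\substack{\eps\to0,\ X'\to X\\ u^\eps(X')\ge0}}\frac{d(X')}\eps,\qquad
\underline J(X)=\liminf_{\substack{\eps\to0,\ X'\to X\\ u^\eps(X')\le0}}\frac{d(X')}\eps .
$$
For a short time the perturbed flow is smooth and depends smoothly on $\eps$. During this time both functions equal the classical solution of the linear problem, and \eqref{StartEqn} holds for both signs with $\eta=C\eps$. By Proposition \ref{StableProp}, for $t\le b<T$,
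$$
-C_b(1+|H|)\le\underline J\le\overline J\le C_b(1+|H|).
$$
The middle inequality holds because $u^\eps$ has zeros converging to $X$.

Let $\pi$ be the nearest point projection to $M_t$. Suppose $\overline J-\phi$ has a strict local maximum, equal to $0$, at $X$. Along a sequence $\eps\to0$, the restriction of $d/\eps-\phi\circ\pi$ to $\{u^\eps\ge0\}$ has local maxima $\alpha_\eps\to0$ at points $X_\eps\to X$. So $\eps(\phi\circ\pi+\alpha_\eps)-d$ supports $\{u^\eps\ge0\}$ at $X_\eps$. By \eqref{GraphEqn}, $L\phi(X)\le f(X)$.

Hence $L\overline J\le f$, and similarly $L\underline J\ge f$. The equation is linear with smooth coefficients, so $L(\overline J-\underline J)\le0$. Proposition \ref{MaxProp} gives $\overline J=\underline J$. This function is a continuous viscosity solution, and is therefore smooth. The last assertion follows from the compactness of $M_a$ and the fact that $u(\cdot,a)\ne0$ off $M_a$.
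\end{proof}

By uniqueness, $J[g,f]$ is linear in $(g,f)$. Put $P_0=J[1,0]$. If $\omega\ge0$ is a smooth path, then $L\omega\le\omega'$, so the maximum principle gives
\begin{equation}\label{PositiveEqn}
J[\omega(0),\omega']\ge\omega .
\end{equation}
In particular $P_0\ge1$. Since $L(\gamma(t)P_0)=\gamma'P_0$, it also gives
\begin{equation}\label{DominateEqn}
|J[g,f]|\le\Big(\sup|g|+\int_0^T\sup|f(\cdot,t)|\,dt\Big)P_0 .
\end{equation}

\section{Jacobi fields near a non-generic singularity}
We begin with sub- and supersolutions in the region $\Omega_K=\{X\in\cR\colon K^2\tau<\rho^2\}$. Near $p_i$ this region corresponds to the ends of the tangent flows. If some end is cylindrical, generic singularities may accumulate there.

\begin{lem}\label{WeightLem}
There are an $N>0$ and a function $W$ comparable to $w$ such that $L(\tau^{-N}W)\ge0$ on $\cR$. For each $\alpha\ge0$ there are a $K$ and functions $W_\alpha^\pm$ on $\overline{\Omega}_K$, comparable to $\rho^{-\alpha}w$, such that $\pm LW^\pm_\alpha\ge0$.
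\end{lem}

\begin{proof}
Let $\psi>0$ be an ambient function with $\rho|D\psi|+\rho^2|D^2\psi|\le\beta\psi$. For a constant $C_*$ to be chosen, let $\chi_\pm$ be smooth positive functions on $[0,\infty)$ that are constant near $0$ and equal to $s\mp C_*$ for $s\ge2C_*+1$. Put $W^\pm=\psi\,\chi_\pm(\rho|H|)$. We claim that, for suitable $C_*=C_*(\beta)$,
\begin{equation}\label{WeightEqn}
\pm LW^\pm\ge\Big(\pm\frac{\psi_t}\psi-\frac{C(\beta)}{\rho^2}\Big)W^\pm .
\end{equation}
Where $\rho|H|\le2C_*+1$ this follows from \eqref{CurvEqn}. Elsewhere write $\Box=\partial_t-\Delta_{M_t}$ and use $LH=0$ to get
$$
LW^\pm=|H|\,\Box(\rho\psi)\mp C_*\Box\psi-2\nabla|H|\cdot\nabla(\rho\psi)\pm C_*|A|^2\psi .
$$
The first two terms add up to $(\psi_t/\psi+O(\rho^{-2}))W^\pm$. By \eqref{CurvEqn}, the third is at most $C(\beta)H^2\psi$ in absolute value. As $|A|^2\ge H^2/n$, the fourth dominates it when $C_*$ is large. This proves \eqref{WeightEqn}.

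Taking $\psi=1$ gives the first assertion, because $\tau\le\rho^2$. For the second take
$$
\psi=\rho^{-\alpha}\exp(\mp K\tau/\rho^2),\qquad K\ge2 .
$$
On $\overline\Omega_K$ we have $K\tau/\rho^2\le1$, so $\beta$ may be chosen independently of $K$. Also
$$
\pm\frac{\psi_t}{\psi}=\pm\frac\alpha{2\rho^2}+\frac{K(\rho^2-\tau)}{\rho^4}\ge\frac{K-\alpha}{2\rho^2}.
$$
So it suffices to take $K$ large.
\end{proof}

The maximum principle gives $P_0\le C\tau^{-N}w$ on $\cR$. Applying it once more, in $\Omega_K$ with $W^+_{2N}$, we obtain
\begin{equation}\label{PolyEqn}
P_0\le C\rho^{-2N}w\quad\mbox{on }\cR .
\end{equation}

Fix $i$ and translate so that $p_i=0$. For small $s$, let $U_s$ and $S_s$ be the subsets of $\cR$ on which $|x|^2+\tau\le s^2$ and $|x|^2+\tau=s^2$, respectively. Let $\mathcal P$ be the class of positive Jacobi fields $P$ that are defined on some $U_{s_0}$ and bounded there by a multiple of $P_0$. With $R=\sqrt{2n}+1$, put
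$$
m(s)=\min\{P(x,T-s^2)\colon x\in M_{T-s^2},\ |x|\le Rs\}.
$$
The set here is nonempty by comparison with shrinking spheres, and it is regular for small $s$. In the next two results the constants do not depend on $P$, but the meaning of ``small $s$'' may.

\begin{lem}\label{GrowthLem}
There are $c,\alpha>0$ such that every $P\in\mathcal P$ satisfies
\begin{equation}\label{GrowthEqn}
m(s')\ge c\,(s/s')^\alpha m(s)\qquad\mbox{for $s$ small and }s'\le s/2 .
\end{equation}
For each $K$ there is a $C$ such that, for $\tau$ small and $|x|\le K\sqrt\tau$,
\begin{equation}\label{CoreEqn}
w\le C,\qquad C^{-1}m(2\sqrt\tau)\le P\le C\,m(\sqrt\tau/2).
\end{equation}
\end{lem}

\begin{proof}
Every sequence of blow-ups at $(0,T)$ has a subsequence converging smoothly, for negative times, to the flow of a connected self-shrinker $\Sigma$. So the parabolic Harnack inequality and compactness give the following. For each $K$ there is a $C$ such that $P(X)\le CP(X')$ whenever $\tau$ is small, $|x|\le K\sqrt\tau$, $|x'|\le K\sqrt{\tau'}$ and $2\tau'\le\tau\le K\tau'$. This and the smooth convergence prove \eqref{CoreEqn}.

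We claim that there is a $\sigma_0>0$ such that, for each $P$ and each small $s$, some $\sigma\in[\sigma_0,\frac12]$ satisfies $m(\sigma s)\ge2m(s)$. Iterating this, and using the Harnack inequality for the last step, gives \eqref{GrowthEqn}.

Suppose the claim fails. Then there are $P_j$ and arbitrarily small $s_j$ with $m_j(s_j)=1$ and $m_j(\sigma s_j)<2$ for $\frac1j\le\sigma\le\frac12$. By \eqref{CoreEqn}, after rescaling, a subsequence converges to a positive Jacobi field $P_\infty$ on $\sqrt\tau\,\Sigma$, $0<\tau\le\frac14$. For each such $\tau$, the minimum of $P_\infty$ over $\{|x|\le R\sqrt\tau\}$ is at most $2$.

Now $\Sigma$ is not flat and has finite Gaussian area. Hence
$$
\int_\Sigma\big(|A|^2\phi^2-|\nabla\phi|^2\big)e^{-|x|^2/4}>0
$$
for a standard cutoff $\phi$ of a large ball. So, on some bounded connected domain containing $\Sigma\cap\bar B_R$, there is a positive Dirichlet eigenfunction $\varphi$ with
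$$
\Delta_\Sigma\varphi-\tfrac12x\cdot\nabla\varphi+|A|^2\varphi=\lambda\varphi,\qquad\lambda>0 .
$$
The function $\tau^{-\lambda}\varphi(x/\sqrt\tau)$ is a Jacobi field, and a positive multiple of it lies below $P_\infty$. Letting $\tau\to0$ gives a contradiction.
\end{proof}

\begin{prop}\label{HarnackProp}
There is a $C_2$ such that every $P\in\mathcal P$ satisfies, for small $s$,
$$
\sup_{S_s}\frac Pw\le C_2\inf_{S_s}\frac Pw .
$$
Moreover, $P/w\to\infty$ at $(0,T)$.
\end{prop}

\begin{proof}
Fix $K\ge4$ so that $W_0^+$, $W_{2N}^+$ and $W_\alpha^-$ are all available on $\Omega=\Omega_K$, where $\alpha$ is given by Lemma \ref{GrowthLem}. Shrink $s_0$ so that \eqref{GrowthEqn} and \eqref{CoreEqn} hold at all scales up to $s_0$. We call $U_{s_0}\setminus\Omega$ the core.

We first prove a lower bound. Let $\sigma$ be small. At points of the core with $4\sqrt\tau\le\sigma$, Lemma \ref{GrowthLem} gives
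$$
P\ge c\,m(\sigma)(\sigma/\rho)^\alpha w .
$$
These points include $U_\sigma\cap\partial\Omega$. For $C$ large and $c$ small, the subsolution
$$
c\,m(\sigma)\,(\sigma^\alpha W_\alpha^--CW_0^+)
$$
is therefore nonpositive on $S_\sigma\cap\Omega$ and at most $P$ on $U_\sigma\cap\partial\Omega$. So it is at most $P$ on $U_\sigma\cap\Omega$. Taking $\sigma=\Gamma s$, with $\Gamma$ a large constant, we get
\begin{equation}\label{LowerEqn}
P/w\ge c\,m(\Gamma s)\quad\mbox{on }S_s .
\end{equation}
By \eqref{GrowthEqn}, $m(s)\to\infty$ as $s\to0$. This proves the second assertion.

For the upper bound, write $\bar m=m(\Gamma s)$ and $\tau_1=(4\Gamma s)^2$. By \eqref{PolyEqn}, $P/w$ is bounded on $S_{s_0}$, so $P/w\le\bar m$ there once $s$ is small. At points of the core with $\tau\ge\tau_1$, Lemma \ref{GrowthLem} gives $P\le Cm(\sqrt\tau/2)\le C\bar m$. Comparison with $W_0^+$ in $\Omega$ then gives
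$$
P/w\le C\bar m\quad\mbox{on }U_{s_0}\cap\{\tau\ge\tau_1\}.
$$
Comparison with $\tau^{-N}W$ gives $P/w\le C\bar m(\tau_1/\tau)^N$ on the rest of $U_{s_0}$. In the core $\tau$ is comparable to $\rho^2$. Hence
$$
P/w\le C\bar m\big(1+(s/\rho)^{2N}\big)
$$
on the core and on $S_{s_0}$. Comparison with $W_0^++s^{2N}W_{2N}^+$ extends this to all of $U_{s_0}$. Thus $P/w\le Cm(\Gamma s)$ on $S_s$, which together with \eqref{LowerEqn} proves the first assertion.
\end{proof}

\begin{cor}\label{RatioCor}
For every perturbation, the limit
$$
\ell_i(g,f)=\lim_{\cR\ni X\to(p_i,T)}\frac{J[g,f](X)}{P_0(X)}
$$
exists. It is linear in $(g,f)$, and $\ell_i(1,0)=1$ and $\ell_i(0,1)>0$.
\end{cor}

\begin{proof}
By \eqref{DominateEqn} it suffices to prove existence when $f$ vanishes for $t$ near $T$. Let $l_-\le l_+$ be the lower and upper limits of $J/P_0$, which are finite. For $\gamma>0$ the function $P=J-(l_--\gamma)P_0$ belongs to $\mathcal P$.

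By the maximum principle, the values of $P/P_0$ on $U_s$ lie between its infimum and supremum on $S_s$. By Proposition \ref{HarnackProp}, applied to $P$ and to $P_0$, these two numbers are positive and their ratio is at most $C_2^2$ when $s$ is small. Therefore
$$
l_+-l_-+\gamma\le C_2^2\,\gamma .
$$
Since $C_2$ does not depend on $\gamma$, we conclude that $l_+=l_-$.

Linearity and $\ell_i(1,0)=1$ are clear. Let $\chi(t)\in[0,1]$ be smooth, with $\chi(0)=1$ and $\chi=0$ for $t\ge T/2$. By \eqref{PositiveEqn},
$$
J[0,1]\ge J[0,\chi]\ge\int_0^t\chi .
$$
So $J[0,\chi]\in\mathcal P$. As above, its ratio to $P_0$ has a positive lower bound on some $U_s$. Hence $\ell_i(0,1)>0$.
\end{proof}

\section{Proof of Theorem \ref{CriterionThm}}
Let $\ell_i$ be given by Corollary \ref{RatioCor}. Suppose $\ell_i(g,f)>0$ for all $i$, and write $\cK=\cK^+$ and $J=J[g,f]$. The other case is the same, with $\cK^-$, $-u^\eps$ and $-J$ in place of $\cK^+$, $u^\eps$ and $J$.

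We first construct an admissible vector field whose displacement \eqref{DisplaceEqn} lies well below $\eps J$ shortly before time $T$. By Proposition \ref{HarnackProp} and Corollary \ref{RatioCor}, $J/w\to+\infty$ as $\rho\to0$. Together with \eqref{DominateEqn} and \eqref{PolyEqn}, this gives $s_1>0$ and $C_3$ such that, on $\cR$,
\begin{equation}\label{JBoundEqn}
J\ge w\ \mbox{ where }\rho\le s_1,\qquad|J|\le C_3(1+|H|)\ \mbox{ where }\rho\ge s_1/2 .
\end{equation}

The singular points at time $T$ with $\rho\ge s_1$ form a compact set $E$ of generic points. Choose $\zeta$, supported in a small neighborhood of $E$ that contains no non-generic point, so that $\zeta H\le0$ at all regular points and $\zeta H=-2C_3|H|$ near $E$. Let $c_0=c_0(\zeta)$ be given by Proposition \ref{BarrierProp}.

On $\cR$, the function $J-\zeta H$ tends to $+\infty$ at every singular point of time $T$. At $(p_i,T)$ this holds because $J/w\to\infty$. At a generic point with $\rho<s_1$ it holds because $J\ge w$ and $w\to\infty$. Near a point of $E$ we have $J-\zeta H\ge C_3(|H|-1)$.

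So the singular set at time $T$ has an open spacetime neighborhood $\mathcal N$ such that $J-\zeta H\ge2c_0+1$ on $\mathcal N\cap\cR$. For small $\delta_0$, the set
$$
E'=(\cM\cap\{|t-T|\le\delta_0\})\setminus\mathcal N
$$
is a compact set of regular points. By \eqref{JBoundEqn}, $J-\zeta H$ is bounded below on $E'\cap\cR$. Let $Y$ be a large multiple of $-Dd$, cut off outside a small neighborhood of $E'$. Then $Z=(Y,\zeta)$ is admissible and
\begin{equation}\label{BelowEqn}
Y\cdot\nu+\zeta H+2c_0\le J-1\quad\mbox{on }\cR\cap\{t\ge T-\delta_0\}.
\end{equation}

Let $\Lambda=\Lambda(Z)$ and $F=\sup_{t\le T+1}|f|$, and put
$$
\delta=\min\Big\{1,\ \delta_0,\ \frac{c_0}{2(\Lambda+F)}\Big\}.
$$
Choose a regular time $a\in(T-\delta,T)$. The subsolution $\cA_\eps$ of Proposition \ref{BarrierProp} is defined on an interval containing $[a,T+\delta]$. By \eqref{DisplaceEqn}, its initial slice is the region bounded by the normal graph over $M_a$ of
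$$
\eps(Y\cdot\nu+\zeta H+2c_0)+O(\eps^2).
$$
By \eqref{BelowEqn} and Proposition \ref{LinearProp}, $u^\eps>0$ on this slice for small $\eps$. By comparison,
$$
u^\eps>0\quad\mbox{on }\Phi_\eps(\cK)\cap\{a\le t\le T+\delta\}.
$$
Every compact subset of $\operatorname{int}\cK$ lies in $\Phi_\eps(\cK)$ for small $\eps$. For $t\le a$ we have $u>0$ on $\operatorname{int}\cK$, and $u^\eps\to u$ uniformly. So $u^\eps$ selects $\cM^+$ on $[0,T+\delta)$.

Finally, suppose $T^+>T+\delta$, and choose a regular time $a'\in(T,T+\delta)$ of $\cM^+$. By what we have just shown, \eqref{StartEqn} holds at time $a'$ for some $\eta(\eps)\to0$. Proposition \ref{StableProp}, applied on $[a',b]$ for each $b<T^+$, shows that $u^\eps$ selects $\cM^+$ on $[0,T^+)$.\qed

\section{Proof of Theorem \ref{MainThm}}
Consider the linear functional $\omega\mapsto\ell_1(\omega(0),\omega')$ on $C^\infty([0,T])$. By \eqref{PositiveEqn} it is nonnegative on nonnegative paths, and its value at $\omega=1$ is $1$. So it is given by a probability measure $\mu$ on $[0,T]$. Since $\int t\,d\mu=\ell_1(0,1)>0$, we have $\mu\ne\delta_0$.

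Let $\omega$ be continuous with $\int\omega\,d\mu>0$. Choose a smooth path $\tilde\omega\le\omega$ on $[0,\infty)$ with $\int\tilde\omega\,d\mu>0$. By Theorem \ref{CriterionThm}, $u^{\eps\tilde\omega}$ selects $\cM^+$ on $[0,T^+)$. By Lemma \ref{PathLem}, $u^{\eps\omega}\ge u^{\eps\tilde\omega}$, so $u^{\eps\omega}$ selects $\cM^+$ as well. The same lemma shows that $u^{\eps\omega}\to u$. The case $\int\omega\,d\mu<0$ is symmetric.

The random variable $\int B\,d\mu$ is a centered Gaussian with variance
$$
\iint\min\{s,t\}\,d\mu(s)\,d\mu(t),
$$
which is positive because $\mu\ne\delta_0$. It is therefore positive with probability $\frac12$ and negative with probability $\frac12$.\qed

\begin{proof}[Proof of Corollary \ref{ExpanderCor}]
By Theorem \ref{MainThm}, the selected flow is almost surely $\cM^+$ or $\cM^-$. By \cite{CS}, $M_T$ is a smooth hypersurface with an isolated singularity modeled on $\mathcal C$. Chodosh, Daniels-Holgate and Schulze \cite{CDHS} prove that, for $2\le n\le6$, the outer and inner flows of such a hypersurface are smooth for a short time. They also prove that the forward rescalings of these flows converge locally smoothly to the outermost self-expanders of $\mathcal C$. These self-expanders minimize the weighted area from one side, and so are stable \cite{CCMS,CDHS}.
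\end{proof}

\end{document}
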